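\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbf E}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\mat}{mat}

\begin{document}

\title[Factors of lattices on affine buildings]
{Trivial Fundamental Groups for the Factors of Lattices on Affine Buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
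Connes showed that the factor of a group with property~(T) has countable
fundamental group, and asked for this group to be computed. We prove that it
is trivial for every uniform lattice on a thick irreducible affine building
of dimension at least two. If the lattice is torsion free, every finite Jones
index in its factor is an integer. The results apply in particular to uniform
lattices in $\mathrm{PGL}_n(\FF_q((t)))$, $n\geq3$, and to lattices on exotic
buildings.
\end{abstract}

\maketitle

\section{Introduction}

A.~Connes~\cite{C1} discovered that Kazhdan's property~(T) restricts the
symmetries of a group von Neumann algebra. Let $M$ be a $\mathrm{II}_1$ factor
with trace~$\tau$. For a matrix $x$ over~$M$ put $\Tr x=\sum_i\tau(x_{ii})$.
The fundamental group of Murray and von Neumann is the subgroup
\[
\cF(M)=\{\Tr p \mid p\in M_k(M)\text{ a projection},\ k\geq1,\
pM_k(M)p\cong M\}
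\]
of $\RR_+^\times$. Connes' theorem says that $\cF(L\G)$ is countable when $\G$
has property~(T) and is icc, meaning that its nontrivial conjugacy classes are
infinite. He posed the problem of computing it~\cite[Chapter~V]{C2}, and
S.~Popa conjectured that it is trivial~\cite{P2}.

The first factors with trivial fundamental group are due to Popa~\cite{P1},
and the first with property~(T) to Chifan, Das, Houdayer and
Khan~\cite{CDHK}. Chifan and Lim~\cite{CL} found property~(T) group factors
whose finite Jones indices are all integers. Property~(T) of a factor does not
by itself force its fundamental group to be trivial~\cite{Su}. The work closest
to ours is the recent preprint~\cite{OA}. It describes all finite index
bimodules over the factors of icc groups commensurable with property~(T)
lattices over local fields \emph{of characteristic zero}. Two families of
higher rank lattices lie outside its scope: those over local fields of positive
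characteristic, and those on exotic buildings, where there is no ambient
algebraic group.

This paper solves Connes' problem for the uniform lattices in both families.
Throughout, a {\bf building} is a thick, locally finite, irreducible affine
building of dimension at least two. A {\bf uniform lattice} is a group of
automorphisms of a building which acts properly and cocompactly.

\begin{thm}\label{main}
Let $\G$ be a uniform lattice on a building. Then $\cF(L\G)=\{1\}$. If $\G$ is
torsion free, then every finite index subfactor of $L\G$ has integer index.
\end{thm}

\noindent
For lattices in $p$-adic groups, \cite{OA} gives much more. Our argument uses
no field and needs no assumption on the type of the building or on the size of
its residues. It does not show that $L\G$ determines~$\G$.

The idea is to turn the problem into one about the reduced $C^*$-algebra,
where the traces of projections form a discrete set. We show that a projection
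$p$ as above is equivalent to projections which are approximated in $L^2$, at
any prescribed polynomial rate, by finitely supported matrices. A Haagerup
inequality then converts $L^2$ estimates into norm estimates.

\subsection{Some facts about matrices}

Let $\G$ be a group with a fixed finite generating set, and let $M=L\G$. A
{\bf matrix} always means a finite rectangular matrix over~$M$. It has an
operator norm $\|x\|$ and a norm $\|x\|_2=(\Tr x^*x)^{1/2}$. It has
{\bf degree} at most~$R$ if its entries are supported on words of length at
most~$R$. Put
\[
d_R(x)=\min\{\|x-a\|_2 \mid \|a\|\leq1,\ a\text{ has degree at most }R\}.
\]
If $x$ and $y$ are contractions, then $d_R(x)\to0$ as $R\to\infty$ by
Kaplansky's density theorem, and
\begin{equation}\label{subadd}
d_{R+R'}(xy)\leq d_R(x)+d_{R'}(y).
\end{equation}
All random variables below take finitely many values, and $\EE$ denotes
expectation.

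\begin{lem}\label{CS}
Random matrices $A$ and $B$ satisfy
$\|\EE AB\|_2^2\leq\|\EE AA^*\|_2\,\|\EE B^*B\|_2$.
\end{lem}
\begin{proof}
Write $\EE AB=ab$, with a block row $a$ and a block column~$b$ such that
$aa^*=\EE AA^*$ and $b^*b=\EE B^*B$. Then
$\|ab\|_2^2=\Tr(a^*abb^*)\leq\|a^*a\|_2\|bb^*\|_2=\|aa^*\|_2\|b^*b\|_2$.
\end{proof}

\begin{lem}\label{trunc}
Let $y$ be a partial isometry. If $a$ has degree at most~$R$ and
$\|a\|\leq K$, where $K\geq1$, then $d_{6KR}(y)\leq2\|y-a\|_2$.
\end{lem}
\begin{proof}
Choose an odd integer $n\in[\pi K,6K]$. The function
\[
F(x)=\sin\bigl(n\arcsin(x\sin(\pi/2n))\bigr)
\]
is an odd polynomial of degree~$n$ with $F(1)=1$. On $[-K,K]$ it satisfies
$|F|\leq1$ and $|F'|\leq2$. A Lipschitz function acts on self-adjoint matrices
with the same Lipschitz constant for $\|\cdot\|_2$. Apply $F$ to
$\left(\begin{smallmatrix}0&a\\a^*&0\end{smallmatrix}\right)$ and to
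$\left(\begin{smallmatrix}0&y\\y^*&0\end{smallmatrix}\right)$, noting that it
fixes the latter.
\end{proof}

\begin{lem}\label{polar}
Let $p$ be a projection and $Z=Zp$. After rows of zeros are added to~$Z$,
there is a matrix $v$ with $v^*v=p$ and $\|v-Z\|_2\leq\|Z^*Z-p\|_2$.
\end{lem}
\begin{proof}
Let $Z=v_0|Z|$ be the polar decomposition, and let $v$ be the column with
blocks $v_0$ and $p-v_0^*v_0$. Then $v-Z=v(p-|Z|)$, and $|1-x|\leq|1-x^2|$ for
$x\geq0$.
\end{proof}

\subsection{The buildings and their lattices}

Let $\G$ be a uniform lattice on a building~$\D$. Then $\D$ is a geodesically
complete CAT(0) space with no Euclidean factor. An element of~$\G$ with finite
conjugacy class has bounded displacement, hence constant displacement by
convexity, and so it is trivial~\cite[II.6.15]{BH}. Thus $\G$ is icc. It has
property~(T), which in this generality is a theorem of
I.~Oppenheim~\cite{Op}.

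The group $\G$ satisfies the Baum--Connes conjecture. Indeed, building on work
of V.~Lafforgue~\cite{L1}, Ma, Tiwari and Yu prove the conjecture for every
group acting properly and cocompactly on a proper CAT(0) space of finite
asymptotic Assouad--Nagata dimension~\cite[Theorem~1.4]{MTY}, and affine
buildings have finite Nagata dimension~\cite[Theorem~3.3]{LS}. As $\D$ is a
cocompact classifying space for proper actions, $K_0(C^*_r\G)$ is finitely
generated. On the image of the assembly map the trace takes values in the ring
generated by the inverses of the orders of the finite
subgroups~\cite[Theorem~0.3]{Lu}. So there is an integer $N_\G\geq1$, equal to
$1$ when $\G$ is torsion free, such that
\begin{equation}\label{traces}
\Tr e\in N_\G^{-1}\ZZ\quad\text{for every projection }e\in M_k(C^*_r\G).
\end{equation}

We also need a Haagerup inequality.

\begin{thm}\label{RD}
There are constants $K$ and $D$ such that $\|a\|\leq K(1+R)^D\|a\|_2$ for every
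matrix $a$ of degree at most~$R$.
\end{thm}

\noindent
Since $\|a\|^2\leq\sum\|a_{ij}\|^2$, this is just property~(RD) for~$\G$, which
was conjectured by A.~Valette. It is due to Ramagge, Robertson and
Steger~\cite{RRS} for groups acting freely on the vertices of an
$\widetilde A_2$ building. For general buildings \cite{MTY} gives a
subexponential bound. That is not enough for us, so we include a proof in
Section~\ref{haagerup}.

\subsection{Bimodules}\label{bimodules}

Let $\G$ and $\La$ be uniform lattices, possibly on different buildings, and
let $M=L\G$. Let $\cH$ be an $L\G$--$L\La$ bimodule of {\bf finite index}, that
is, of finite dimension on both sides. We can identify $\cH$ with a space
$L^2(M)^kp$ of rows, where $p\in M_k(M)$ is a projection. The right action is
then given by a unital normal homomorphism
\[
\pi:L\La\longrightarrow Q=pM_k(M)p,
\]
and the left dimension of $\cH$ is $t=\Tr p$. Put $P=\pi(L\La)$. The bimodule
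is irreducible when $P'\cap Q=\CC p$, and in general it is a finite sum of
irreducible ones.

A {\bf frame} is a matrix $v$ with $v^*v=p$. Fix a finite symmetric generating
set $S$ of~$\La$ containing~$1$. Sections~\ref{detours} and~\ref{approx} are
devoted to the next statement.

\begin{thm}\label{smooth}
Suppose that $\cH$ is irreducible and $\La$ preserves types. For every
$\alpha>0$ there are arbitrarily large $R$ for which some frame $v$ satisfies
\[
d_R(v\pi(s)v^*)\leq R^{-\alpha}\qquad\text{for all }s\in S.
\]
\end{thm}

\begin{cor}\label{dimension}
The left dimension of every finite index $L\G$--$L\La$ bimodule lies in
$N_\G^{-1}\ZZ$.
\end{cor}
\begin{proof}
Passing to a finite index subgroup of~$\La$ and then decomposing~$\cH$, we may
assume the hypotheses of Theorem~\ref{smooth}. Use it with $s=1$ and
$\alpha>D$. Taking a real part, we get a self-adjoint contraction $a$ of degree
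at most~$R$ with $\|a-vv^*\|_2\leq R^{-\alpha}$. Then
$\|a^2-a\|_2\leq3R^{-\alpha}$. For large~$R$, Theorem~\ref{RD} gives
$\|a^2-a\|<1/4$. Hence $e=1_{(1/2,\infty)}(a)$ is a projection over $C^*_r\G$,
and $\|e-a\|_2\leq2\|a^2-a\|_2$. It follows that
\[
\bigl|\sqrt{\Tr e}-\sqrt t\,\bigr|\leq\|e-vv^*\|_2\leq7R^{-\alpha}.
\]
Now let $R\to\infty$ and use~\eqref{traces}.
\end{proof}

\subsection*{Proof of Theorem~\ref{main}}
An isomorphism $M\cong pM_k(M)p$ makes $L^2(M)^kp$ a finite index bimodule of
left dimension $\Tr p$. So the multiplicative group $\cF(M)$ is contained in
$N_\G^{-1}\ZZ$, and must be trivial. If $M_0\subseteq M$ is a finite index
subfactor with basic construction~$M_1$, then $L^2(M_1)$ is an $M$--$M$
bimodule of dimension $[M:M_0]$ on each side. Thus
$[M:M_0]\in N_\G^{-1}\ZZ$.\hfill$\qedsymbol$

\section{Mixing Chains}\label{detours}

In this section $\La$ is a type preserving uniform lattice on~$\D$, and $\rho$
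is a unitary representation of~$\La$ on~$\cK$ without nonzero invariant
vectors. By property~(T) it has no almost invariant vectors.

\begin{defn}
A {\bf step} is a random pair $(z,z')$ of elements of~$\La$. Its {\bf label}
is $z^{-1}z'$. The step is {\bf $\theta$-mixing} if
\[
\|\EE\,\rho(z)\xi(z^{-1}z')\|\leq\theta\sup_h\|\xi(h)\|
\]
for every bounded function $\xi:\La\to\cK$. A {\bf $\theta$-chain} of
length~$m$ from $\nu$ to~$\nu'$ is a random sequence $z_0,\dots,z_m$ such that
$z_0$ has law~$\nu$, $z_m$ has law~$\nu'$, and each step $(z_{i-1},z_i)$ is
$\theta$-mixing.
\end{defn}

Mixing depends only on the law of a step. It is preserved by left translation
and by convex combinations of laws. It is also preserved by reversal, as one
sees on replacing $\xi(h)$ by $\rho(h)\xi(h^{-1})$. Taking $\xi$ constant shows
that the law $\nu$ of either end of a $\theta$-mixing step satisfies
$\|\rho(\nu)\|\leq\theta$. Conversely, if $z$ has such a law and $h$ is
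independent of~$z$, then $(z,zh)$ is $\theta$-mixing. So chains may be
translated, reversed, concatenated and lengthened by trivial steps, and we may
form convex combinations of chains of equal length.

\begin{lem}\label{chains}
There is a constant $K$ with the following property. Let $\theta>0$ be small
and put $\ell=K\log(1/\theta)$. There is a probability measure $\nu$ on the
ball of radius~$\ell$ in~$\La$, with $\|\rho(\nu)\|\leq\theta$, such that for
each $s\in S$ some $\theta$-chain of length at most~$\ell$ joins $\nu$
to~$s\nu$. The labels in these chains have length at most~$\ell$.
\end{lem}

We take for $\nu$ a spherical average, and move it along a detour in the Weyl
group. Detours of this kind occur in Lafforgue's proof of strong
property~(T)~\cite{L2}. The decay estimate~\eqref{decay} below is a form of
the Howe--Moore property; compare~\cite{CT}.

\begin{proof}
Let $W$ be the Weyl group, with Coxeter generators $r_i$ and length
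function~$l$. The building is regular~\cite{Pa}: every panel of type~$i$ lies
in the same number $q_i+1\geq3$ of chambers. Let $S_w(C)$ be the set of
chambers at Weyl distance~$w$ from a chamber~$C$, and let $\cC_0$ be a set of
representatives for the finitely many $\La$-orbits of chambers.

Consider the Hilbert space of $\cK$-valued functions $F$ on chambers with
$F(\lambda C)=\rho(\lambda)F(C)$, normed by
$\|F\|^2=\sum_{C\in\cC_0}|\La_C|^{-1}\|F(C)\|^2$. This norm is equivalent to
the supremum norm. Let $t_wF(C)$ be the mean of $F$ over $S_w(C)$. Then
$t_{ww'}=t_wt_{w'}$ when lengths add, and
\[
t_{r_i}=P_i-q_i^{-1}(1-P_i),
\]
where $P_i$ is the orthogonal projection which averages over panels of
type~$i$. As the building is gallery connected and $\rho$ has no almost
invariant vectors, there is $c_0>0$ with $\max_i\|F-P_iF\|\geq c_0\|F\|$ for
all~$F$.

The proper parabolic subgroups of~$W$ are finite. So for some $n$ every
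reduced word of length~$n$ contains every generator. Suppose $l(w)=n$,
$\|F\|=1$ and $\|t_wF\|^2=1-\beta^2$, with $\beta\geq0$. For any $F'$,
\begin{gather*}
\|t_{r_i}F'\|^2\leq\|F'\|^2-\tfrac34\|F'-P_iF'\|^2,\\
\|t_{r_i}F'-F'\|\leq\tfrac32\|F'-P_iF'\|.
\end{gather*}
Applying the $n$ factors of $t_w$ one at a time, we deduce that
$\|F-P_iF\|\leq(3n+2)\beta$ for every~$i$. Hence $\beta\geq c_0/(3n+2)$, and so
$\|t_w\|<1$. Cutting reduced words into pieces of length~$n$ gives
constants $K_1,c_1>0$ with
\begin{equation}\label{decay}
\sup_C\|t_wF(C)\|\leq K_1e^{-c_1l(w)}\sup_C\|F(C)\|\qquad(w\in W).
\end{equation}

Define the \emph{position} of a chamber $C$ to be a uniformly random element
of the finite set $\{z\in\La\mid z^{-1}C\in\cC_0\}$. Let $\nu_w(C)$ be the law
of the position of a uniformly random chamber $C_1\in S_w(C)$. Then
$\lambda\nu_w(C)=\nu_w(\lambda C)$. Suppose $l(wr_i)>l(w)$, and choose $C_2$
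uniformly in $S_{r_i}(C_1)$. It is uniformly distributed in $S_{wr_i}(C)$. The
positions $z,z'$ of $C_1,C_2$ therefore form a step from $\nu_w(C)$ to
$\nu_{wr_i}(C)$, whose label has bounded length. The function
\[
F(C_1)=\EE\,[\rho(z)\xi(z^{-1}z')\mid C_1]
\]
makes sense for every chamber $C_1$, does not depend on $C$ or~$w$, and is
equivariant. By~\eqref{decay} the step is $K_1e^{-c_1l(w)}$-mixing.

The Cayley graph of~$W$ is quasi-isometric to a Euclidean space of dimension
at least two. So there is $K_2$ such that, for large~$L$, any two elements with
lengths in $[L-1,L+1]$ are joined by a path of at most $K_2L$ edges on which
$l\geq L/K_2$. Choose an integer $L$ comparable to $\log(1/\theta)$ with
$K_1e^{-c_1L/K_2}\leq\theta$. Then $\nu_w(C)$ and $\nu_{w'}(C)$ are joined by a
$\theta$-chain of length at most $K_2L$ whenever $l(w),l(w')\in[L-1,L+1]$.

Fix $w$ of length~$L$. Given $i$, let $w'$ be the shorter of $w$ and~$r_iw$.
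A convex combination of two chains joins $\nu_w(C)$ to
\[
\frac{\nu_{w'}(C)+q_i\,\nu_{r_iw'}(C)}{q_i+1}
=\frac1{q_i+1}\sum_{C'}\nu_{w'}(C'),
\]
where $C'$ runs over all chambers on the type~$i$ panel of~$C$. The right side
depends only on that panel. So $\nu_w(C)$ and $\nu_w(C')$ are joined by a
$\theta$-chain of length at most $2K_2L$ whenever $C$ and $C'$ are adjacent.
Finally fix a chamber $C_0$, put $\nu=\nu_w(C_0)$, and follow a gallery from
$C_0$ to $sC_0$.
\end{proof}

\section{Approximation of Frames}\label{approx}

\subsection*{Proof of Theorem~\ref{smooth}}

We keep the notation of~\S\ref{bimodules}. We shall improve a frame
repeatedly, using two averaging operations. The first is over~$\La$, along
mixing chains. It leaves an error which is almost annihilated by the improved
frame, but need not be smaller than before. The second is over~$\G$, and
removes that error.

We first fix the data for the second operation. Let $0<\eta<1/10$ and
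$\beta=\eta/3$. Let $S_\G$ be a finite symmetric generating set of~$\G$
containing~$1$. Since $\G$ is icc with property~(T), there is
$\kappa\in(0,1)$ such that the average of the conjugations by elements
of~$S_\G$ has norm at most~$\kappa$ on $L^2(M)\ominus\CC$.

As a right $P$-module, $\cH$ is isomorphic to a space of columns $e_0L^2(P)^n$,
for some projection $e_0\in M_n(P)$. The left action becomes a homomorphism
$\phi:M\to e_0M_n(P)e_0$. Regard $\cH^n\cong e_0L^2(M_n(P))$ as a space of rows
over $L^2(M)$, on which $M_n(P)$ acts by right multiplication. The nonzero
vector $\zeta\in\cH^n$ corresponding to~$e_0$ satisfies
$\gamma\zeta=\zeta\phi(\gamma)$ for $\gamma\in\G$.

The universal $C^*$-algebra generated by contractions $Y_s$, $s\in S$, with
$Y_s^*=Y_{s^{-1}}$, maps onto a weakly dense subalgebra of~$P$ by
$Y_s\mapsto\pi(s)$. By Kaplansky's theorem we can approximate each
$\phi(\gamma)$, $\gamma\in S_\G$, in the strong$^*$ topology by the image
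$w_\gamma(\pi)$ of an $n\times n$ matrix $w_\gamma$ of polynomials in
the~$Y_s$, without constant term and of universal norm at most~$1$. We may
assume $w_{\gamma^{-1}}=w_\gamma^*$. Then
\[
T\xi=\frac1{|S_\G|}\sum_{\gamma\in S_\G}\gamma^{-1}\xi\,w_\gamma(\pi)
\]
is a self-adjoint operator on $\cH^n$ which does not increase the operator norm
of a row. Choose the approximations so that
$\|T\zeta\|_2>\kappa^\beta\|\zeta\|_2$. This inequality defines an open cone.
So there are a row $y\in\cH^n$ with $\|y\|\leq1$ and a number $\delta>0$ such
that every $\xi\in\cH^n$ with $\|\xi-y\|_2\leq3\delta$ lies in the cone and has
$\|\xi\|_2\geq\delta$. By the spectral theorem and Jensen's inequality, such a
vector satisfies
\begin{equation}\label{signal}
\|T^j\xi\|_2\geq\delta\kappa^{\beta j}\qquad(j\geq1).
\end{equation}
When a matrix such as $v^*$ multiplies an $n$-tuple of rows, it is understood
to act on each of them.

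\begin{lem}\label{improve}
There is $\e_*>0$ with the following property. Suppose $0<\e\leq\e_*$,
$R\geq1$, and $v$ is a frame with
\[
d_R(v\pi(s)v^*)\leq\e\quad(s\in S),\qquad d_R(yv^*)\leq2\delta.
\]
Put $R'=\e^{-\eta}R$. Then there is a frame $v'$ with
\[
d_{R'}(v'\pi(s)v'^*)\leq\e^{4/3}\quad(s\in S),\qquad
d_{R'}(yv'^*)\leq d_R(yv^*)+\e^{1/2}.
\]
\end{lem}

The lemma implies the theorem. Put $\e_j=\e_0^{(4/3)^j}$, where
$\e_0\leq\e_*$ is so small that $\sum_j\e_j^{1/2}\leq\delta$. Start with the
frame $v_0=p$, and choose $R_0$ such that $d_{R_0}(\pi(s))\leq\e_0$ for
$s\in S$ and $d_{R_0}(y)\leq\delta$. Iteration gives frames $v_j$ and numbers
$R_j\to\infty$ with
\[
d_{R_j}(v_j\pi(s)v_j^*)\leq\e_j,\qquad
R_j=R_0\prod_{i<j}\e_i^{-\eta}\leq R_0\e_j^{-3\eta}.
\]
It suffices to have taken $3\eta<1/\alpha$.

The rest of this section proves Lemma~\ref{improve}. Constants may depend on
the data fixed so far, but not on $v$, $R$ or~$\e$, and $\e$ is assumed small.
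Write $a\lesssim b$ if $a\leq(\log1/\e)^Kb$ for a constant~$K$. The symbol
$O(\e^c)$ denotes a matrix whose norm $\|\cdot\|_2$ is $\lesssim\e^c$. A
matrix is {\bf short} if its degree is $\lesssim R$, and {\bf bounded} if its
operator norm is at most a constant.

\subsection{Averaging over $\La$}

Put $u(\lambda)=v\pi(\lambda)v^*$ and $q=u(1)$. Let $\rho$ be the conjugation
representation of~$\La$ on $L^2(Q)\ominus\CC p$. It has no nonzero invariant
vectors, because $\cH$ is irreducible. Take $\nu$ and $\ell\lesssim1$ from
Lemma~\ref{chains} with $\theta=\e^2$. From now on mixing means
$\e^2$-mixing. For a mixing step $(z,z')$ and matrices $\xi(h)=q\xi(h)q$,
separating the scalar part gives
\begin{equation}\label{mix}
\|\EE\,u(z)\xi(z^{-1}z')u(z)^*\|_2
\leq\e^2\sup_h\|\xi(h)\|_2+t^{-1/2}\sup_h|\Tr\xi(h)|.
\end{equation}

For $h\in\La$ of length at most~$\ell$, \eqref{subadd} provides a short
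contraction $a(h)=u(h)+O(\e)$. Replace it by $(a(h)+a(h^{-1})^*)/2$, and then
multiply by the scalar $t/\Tr(a(h)u(h)^*)$. We obtain short matrices with
\begin{gather*}
a(h)=u(h)+O(\e),\qquad \|a(h)\|-1\lesssim\e,\\
a(h^{-1})=a(h)^*,\qquad \Tr(a(h)u(h)^*)=t.
\end{gather*}
A product of $\lesssim1$ of them has norm at most~$2$. Define
\[
x=\sum_z\nu(z)\,a(z)u(z)^*.
\]
Then $x=xq=q+O(\e)$ and $\Tr x=t$.

\begin{lem}\label{average}
Let $1=z_0,z_1,\dots,z_m$ be a random sequence in~$\La$, with $m\lesssim1$,
whose labels $h_i=z_{i-1}^{-1}z_i$ have length at most~$\ell$. Suppose that
$z_1$ has law~$\nu$ and every step after the first is mixing. Then
\[
\EE\,a(h_1)\cdots a(h_m)u(z_m)^*=x+O(\e^{3/2}).
\]
\end{lem}
\begin{proof}
Put $F_i=a(h_1)\cdots a(h_i)u(z_i)^*$, so that $\EE F_1=x$. The matrices
\[
e(h)=a(h)u(h)^*-q,\qquad D_i=a(h_1)\cdots a(h_{i-1})-u(z_{i-1})
\]
are bounded and $O(\e)$. Moreover $e(h)=e(h)q$ and $\Tr(qe(h))=0$. For
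$i\geq2$,
\[
F_i-F_{i-1}=u(z_{i-1})e(h_i)u(z_{i-1})^*+D_i\,e(h_i)u(z_{i-1})^*.
\]
By~\eqref{mix} the first term has expectation $O(\e^3)$. By Lemma~\ref{CS},
the squared norm of the expectation of the second is at most
\[
\|\EE D_iD_i^*\|_2\;\|\EE\,u(z_{i-1})e(h_i)^*e(h_i)u(z_{i-1})^*\|_2.
\]
The first factor is $\lesssim\e$. The second is $\lesssim\e^2$ by~\eqref{mix},
since $\Tr(e(h)^*e(h))\lesssim\e^2$. Summing over~$i$ finishes the proof.
\end{proof}

For families of matrices indexed by the support of~$\nu$, let $\col(x_z)$ be
the column with blocks $\nu(z)^{1/2}x_z$, and let $\mat(x_{z,z'})$ be the
matrix with blocks $\nu(z)^{1/2}\nu(z')^{1/2}x_{z,z'}$. In either of our two
norms, these are no larger than the largest member of the family. Put
\[
X=\col(xu(z)^*),\qquad X_0=\col(a(z)^*),\qquad X_1=\col(u(z)^*).
\]
These three matrices are bounded and differ by $O(\e)$. The second is short,
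and $X_1^*X_1=q$. Since $\Tr(x^*x-q)=\|x-q\|_2^2\lesssim\e^2$,
inequality~\eqref{mix} gives
\begin{equation}\label{isom}
X^*X=q+O(\e^2).
\end{equation}

\begin{lem}\label{intertwine}
There are short matrices $A_s$, $s\in S$, with $A_s^*=A_{s^{-1}}$ and
$\|A_s\|-1\lesssim\e$, such that
\[
A_s=X_1u(s)X_1^*+O(\e),\qquad A_sX=Xu(s)+O(\e^{3/2}).
\]
\end{lem}
\begin{proof}
Let $g\in\La$ have length at most $2\ell+1$. Concatenating translates of the
chains of Lemma~\ref{chains} gives a chain from $\nu$ to~$g\nu$. We may take
its length to be $\lesssim1$ and independent of~$g$. Add the initial point $1$
and the final point~$g$. This gives a random path from $1$ to~$g$ whose labels
$h_1,\dots,h_m$ have length at most~$\ell$, with $h_1$ and $h_m^{-1}$ of
law~$\nu$. Put
\[
b(g)=\EE\,a(h_1)\cdots a(h_m)=u(g)+O(\e).
\]
Reversing the path and translating by $g^{-1}$ gives a path of the same kind
for~$g^{-1}$. After averaging the two choices, we may therefore assume
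$b(g^{-1})=b(g)^*$. Define
\[
A_s=\mat\bigl(b(z^{-1}sz')\bigr).
\]
Only the last assertion needs proof.

Fix $z$. Choose $z'$ with law~$\nu$, follow the random path from $1$ to
$g=z^{-1}sz'$, and then go on to $gh$, where $h$ is independent with
law~$\nu$. The steps which come from the chains are convex combinations of
mixing steps. Each of the last two steps joins $g$ to its product with an
independent element. They are mixing as well, because $g$ has law
$z^{-1}s\nu$. Since $u(h)^*u(z')^*=u(gh)^*u(z^{-1}s)$, Lemma~\ref{average}
yields
\begin{align*}
\EE\,b(z^{-1}sz')\,xu(z')^*
&=\EE\,a(h_1)\cdots a(h_m)a(h)\,u(gh)^*\,u(z^{-1}s)\\
&=xu(z)^*u(s)+O(\e^{3/2}),
\end{align*}
uniformly in~$z$. This is the required estimate for $A_sX$.
\end{proof}

\subsection{Averaging over $\G$}

\begin{lem}\label{row}
There are a bounded row $f=fp$ with $\e^\beta\lesssim\|f\|_2$ and a bounded
short row $B$ such that
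\[
B=fv^*X^*+O(\e^{3/2}).
\]
\end{lem}
\begin{proof}
Let $j\lesssim1$ be the least integer with $\kappa^j\leq\e$. Choose
$\gamma_1,\dots,\gamma_j$ independently and uniformly in~$S_\G$. Put
$\gamma=\gamma_1\cdots\gamma_j$ and $w=w_{\gamma_1}\cdots w_{\gamma_j}$, so that
$T^j\xi=\EE\,\gamma^{-1}\xi w(\pi)$. Write $w(A)$ and $w(u)$ for the values of
$w$ at the families $(A_s)$ and $(u(s))$.

The $A_s$ become contractions after division by a common number
$1+\e'$, with $\e'\lesssim\e$. Hence $\|w_{\gamma_i}(A)\|-1\lesssim\e$, and
every partial product of $w(A)$ has norm at most~$2$. Telescoping in
Lemma~\ref{intertwine}, and recalling that there are no constant terms, we find
\begin{equation}\label{tele}
X^*w(A)=w(u)X^*+O(\e^{3/2}),\qquad w(A)=Xw(u)X^*+J,
\end{equation}
where the random matrix $J$ is bounded and $O(\e)$.

Choose a contraction $y_0$ of degree at most~$R$ with
$\|y_0-yv^*\|_2\leq2\delta$. The row
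\[
\widetilde B=\EE\,\gamma^{-1}y_0X_0^*w(A)
\]
is bounded and short. Write $y_0X_0^*=y_0X^*+r$, where the row $r$ is bounded
and $O(\e)$. Apply the first formula of~\eqref{tele} to $y_0X^*$ and the second
to~$r$. With $\xi=(y_0+rX)v\in\cH^n$ this gives
\[
\widetilde B=(T^j\xi)v^*X^*+\EE\,\gamma^{-1}rJ+O(\e^{3/2}).
\]
Now $rr^*$ is an element of~$M$ with $\|rr^*\|_2\lesssim\e$ and
$\tau(rr^*)\lesssim\e^2$. By Lemma~\ref{CS} and the choice of~$\kappa$,
\[
\|\EE\,\gamma^{-1}rJ\|_2^2\leq\|\EE\,\gamma^{-1}rr^*\gamma\|_2\,\|\EE J^*J\|_2
\lesssim(\kappa^j\e+\e^2)\,\e\lesssim\e^3.
\]
The row $\xi$ is bounded and $\|\xi-y\|_2\leq3\delta$. So $T^j\xi$ is bounded,
and $\|T^j\xi\|_2\geq\delta(\kappa\e)^\beta$ by~\eqref{signal}. Let $f$ be the
one of its $n$ components with largest $\|\cdot\|_2$, and let $B$ be the
corresponding component of~$\widetilde B$.
\end{proof}

\subsection{The new frame}

If $\lambda=s_1\cdots s_m$ with $s_i\in S$ and $m\lesssim1$, then
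Lemmas~\ref{intertwine} and~\ref{row}, with~\eqref{isom}, show that
\begin{equation}\label{coeff}
f\pi(\lambda)f^*=BA_{s_1}\cdots A_{s_m}B^*+O(\e^{3/2}).
\end{equation}
Put $\sigma=t^{-1/2}\|f\|_2$ and $Z=\sigma^{-1}\col(f\pi(z)^*)$. Then
$\|Z\|\lesssim\e^{-\beta}$. Since $\|\rho(\nu)\|\leq\e^2$,
\[
Z^*Z=\sigma^{-2}\sum_z\nu(z)\,\pi(z)f^*f\pi(z)^*=p+O(\e^{2-2\beta}).
\]
Lemma~\ref{polar} gives a frame $v'=Z+O(\e^{2-2\beta})$. Up to rows and columns
of zeros,
\[
v'\pi(s)v'^*=\sigma^{-2}\mat\bigl(f\pi(z^{-1}sz')f^*\bigr)+O(\e^{2-3\beta}).
\]
By~\eqref{coeff}, this partial isometry differs by $O(\e^{3/2-2\beta})$ from a
short matrix of norm $\lesssim\e^{-2\beta}$. Also $fv^*=BX_0+O(\e)$, so the
partial isometry $v'v^*$ differs by $O(\e^{1-\beta})$ from the short matrix
$\sigma^{-1}\col(BX_0a(z)^*)$, whose norm is $\lesssim\e^{-\beta}$. By
Lemma~\ref{trunc} there is $R_1\lesssim\e^{-2\beta}R$ with
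\[
d_{R_1}(v'\pi(s)v'^*)\lesssim\e^{3/2-2\beta},\qquad
d_{R_1}(v'v^*)\lesssim\e^{1-\beta}.
\]
Recall that $\beta=\eta/3<1/30$. For small~$\e$ we have $R+R_1\leq R'$, and the
first of these distances is at most $\e^{4/3}$. The bound for $d_{R'}(yv'^*)$
follows from~\eqref{subadd}, because $yv'^*=(yv^*)(v'v^*)^*$.

This proves Lemma~\ref{improve}, and with it
Theorem~\ref{smooth}.\hfill$\qedsymbol$

\section{The Haagerup Inequality}\label{haagerup}

\subsection*{Proof of Theorem~\ref{RD}}

As in~\cite{MTY}, we localize the operator norm and sort paths according to a
centre in~$\D$. Here paths are also weighted by their variance, and this leads
to a doubling inequality. The notation of Sections~\ref{detours}
and~\ref{approx} is no longer in force.

Fix $o\in\D$, and choose $r_0>0$ such that every point is within $r_0$ of
$\G o$. Let $h(r)$ be the supremum of $\|f\|/\|f\|_2$ over nonzero $f\in\CC\G$
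supported on $\{\gamma\mid d(o,\gamma o)\leq r\}$. It is enough to find a
constant $K$ such that
\begin{equation}\label{doubling}
h(r)\leq K\,h(r/2)\qquad(r\geq8r_0).
\end{equation}
At the cost of a factor~$2$ we may test $h(r)$ on nonnegative symmetric
functions~$f$. Normalize $f$ by $\|f\|=1$, and regard it as the kernel
$f(x^{-1}y)$ on $\ell^2(\G)$. Inequalities between kernels are entrywise.

Since $\D$ has finite Nagata dimension, there are $N$ and $b\geq3$ with the
following property. For each $s>0$ there is a partition of~$\D$ into pieces of
diameter at most $(b-2)s$ such that each closed ball of radius~$s$ meets at
most $N$ pieces. For a piece~$E$, let $E^+$ be the union of the closed
$s$-balls centred in~$E$, and call it an {\bf $s$-patch}. The $s$-patches have
diameter at most~$bs$, each point lies in at most $N$ of them, and each set of
diameter at most~$s$ lies in one.

For a path $\omega=(x_1,\dots,x_n)\in\G^n$, let $m(\omega)\in\D$ be the point
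which minimizes $\sum_id(x_io,\cdot)^2$. Call the minimum $r^2V(\omega)$. The
CAT(0) inequality gives
\begin{equation}\label{variance}
\sum_id(x_io,z)^2\geq r^2V(\omega)+n\,d(m(\omega),z)^2\qquad(z\in\D).
\end{equation}
For $E\subseteq\D$ define
\[
W^{(n)}_E(x,y)=\sum_{\substack{x_1=x,\ x_n=y\\ m(\omega)\in E}}
e^{-V(\omega)}\prod_{i<n}f(x_i^{-1}x_{i+1}).
\]
This kernel is symmetric, additive in~$E$, and equivariant under left
translation. It has finitely many nonzero entries when $E$ is bounded. Also
$W^{(n)}_\D\leq f^{n-1}$, so $a_n=\|W^{(n)}_\D\|\leq1$. Consequently, for
$\xi\geq0$ and any~$s$,
\begin{equation}\label{bessel}
\sum_U\|W^{(n)}_U\xi\|_2^2\leq\Bigl\|\sum_UW^{(n)}_U\xi\Bigr\|_2^2
\leq N^2\|\xi\|_2^2,
\end{equation}
where $U$ runs over the $s$-patches.

Let $f_U$ be the compression of $f$ to $\{x\mid xo\in U\}$. Summing over
$r$-patches we have $f\leq\sum_Uf_U$, whence $1\leq N\sup_U\|f_U\|$. Since
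$W^{(n)}_\D\geq e^{-b^2n}f_U^{n-1}$ for each such~$U$,
\begin{equation}\label{lower}
e^{-K_0n}\leq a_n\leq1,\qquad K_0=b^2+\log N.
\end{equation}

Put $\theta=1/(4b^2)$ and $s=\theta r$. Cut a path with $3n$ points into three
paths with $n$ points. If their centres do not lie in one $s$-patch, then two
of the centres are more than $s$ apart. In that case \eqref{variance} shows
that $V$ of the whole path exceeds the sum of its three values on the parts by
at least $n\theta^2/2$. In every case it is at least that sum. Omitting the
superscript~$(n)$ on the right, we get
\[
W^{(3n)}_\D\leq e^{-n\theta^2/2}\,W_\D fW_\D fW_\D+\sum_UW_UfW_UfW_U,
\]
with $U$ running over the $s$-patches. By~\eqref{bessel},
\[
a_{3n}\leq e^{-n\theta^2/2}a_n^3+N^2\sup_U\|W^{(n)}_U\|.
\]
By~\eqref{lower}, the sequence $3^{-j}\log a_{3^j}$ cannot keep decreasing by
$\theta^2/12$. So there is $n=3^j$, with $1\leq j\leq2+12K_0/\theta^2$, for
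which $a_{3n}\geq e^{-n\theta^2/4}a_n^3$. Fix this~$n$. Then
\[
N^2\sup_U\|W_U\|\geq(1-e^{-\theta^2/4})e^{-3K_0n}.
\]
Hence there is a set $U$ of diameter at most $bs$ with $\mu=\|W_U\|\geq\mu_0$,
where $\mu_0>0$ is independent of $r$ and~$f$. After translating~$U$ we may
assume that it contains a point $z_0$ within $r_0$ of~$o$.

Let $\xi\geq0$ be a finitely supported unit vector with $W_U\xi=\mu\xi$, and
write $g\xi$ for its left translate by $g\in\G$. Use the partition at
scale~$bs$, and for a piece $E$ put $\G_E=\{g\mid gz_0\in E\}$. If $g\in\G_E$,
then $gU\subseteq E^+$, so
\[
\mu\langle g\xi,\xi\rangle=\langle g\xi,W_{gU}\xi\rangle
\leq\langle g\xi,W_{E^+}\xi\rangle.
\]
The set $\G_Eo$ has diameter at most $b^2s+2r_0\leq r/2$. By duality,
\[
\sum_{g\in\G_E}\langle g\xi,W_{E^+}\xi\rangle^2\leq h(r/2)^2\|W_{E^+}\xi\|_2^2.
\]
Summing over $E$ and using~\eqref{bessel}, we obtain
\[
\|\xi*\xi^*\|_2^2=\sum_{g\in\G}\langle g\xi,\xi\rangle^2
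\leq\mu^{-2}N^2h(r/2)^2.
\]
The trace property gives $\|\xi^**\xi\|_2=\|\xi*\xi^*\|_2$. Therefore
\[
\mu\leq\langle f^{n-1}\xi,\xi\rangle\leq\|f^{n-1}\|_2\,\|\xi^**\xi\|_2
\leq\|f\|_2\,\mu^{-1}N\,h(r/2).
\]
Thus \eqref{doubling} holds with $K=2N\mu_0^{-2}$, and Theorem~\ref{RD}
follows.\hfill$\qedsymbol$

\section{Two Families of Lattices}

\subsection{The case of local fields of positive characteristic}

For $n\geq3$ the group $\mathrm{PGL}_n(\FF_q((t)))$ acts faithfully, properly
and cocompactly on a building of type $\widetilde A_{n-1}$. Cartwright and
Steger~\cite{CS} constructed lattices in it which act simply transitively on
the vertices, for every $n$ and~$q$.

\begin{cor}
Let $\G$ be a cocompact lattice in $\mathrm{PGL}_n(\FF_q((t)))$, where
$n\geq3$. Then the amplifications $(L\G)^r$, $r>0$, are pairwise
non-isomorphic.
\end{cor}
\begin{proof}
This restates the first assertion of Theorem~\ref{main}.
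\end{proof}

\subsection{The case of $\widetilde A_2$ groups}

The groups defined by the triangle presentations of~\cite{CMSZ} act simply
transitively on the vertices of $\widetilde A_2$ buildings. Many of these
buildings are exotic. By Theorem~\ref{main}, the factors of all these groups
have trivial fundamental group. There is a corresponding statement for pairs.

\begin{cor}
Let $\G$ and $\La$ be torsion free $\widetilde A_2$ groups, or more generally
torsion free uniform lattices on any two buildings. If $L\La\cong(L\G)^r$, then
$r=1$.
\end{cor}
\begin{proof}
By Corollary~\ref{dimension}, applied in both directions, $r$ and $1/r$ are
integers.
\end{proof}

\end{document}
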